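# Rational stability of asymptotic slope one for mapping class groups of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hatcher and Wahl proved that the homology of the mapping class group of $N\#P^{\#n}$ is stable in degrees up to about $n/2$. For $P=S^1\times S^2$ and every $N$, we prove rational stability in degrees up to $n-O(n/\log n)$. In particular, the reduced rational homology of $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ vanishes in this range, which improves the range $4n/5$ of Hatcher and Vogtmann. For arbitrary $P$ we prove rational stability of slope $2/3$, and show that no larger slope holds for all $P$.

## 1. Introduction

Let $N$ and $P$ be compact connected oriented 3-manifolds. Let $R\subset\partial N$ be a compact subsurface containing a boundary component $\partial_0N$. Put
$$N_n=N\#P^{\#n},\qquad \Gamma^P_n(N,R)=\pi_0\mathrm{Diff}(N_n\text{ rel }R).$$
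As in [HW], $A^P_n(N,R,T)$ is the quotient by twists along spheres and along discs with boundary in an invariant subsurface $T$ disjoint from $R$. Gluing a punctured copy of $P$ to a disc in $\partial_0N$ defines the stabilization maps.

### Previous results

Hatcher and Wahl [HW, Theorem 1.1] proved, for either family $K_n$, that
$$H_i(K_n,K_{n-1};\mathbb Z)=0\quad\text{for }2i\le n-2 .$$
Randal-Williams and Wahl [RW] extended stability for the mapping class groups to twisted coefficients. I know of no slope better than $1/2$ for general $N$, even rationally. See [B+] for a recent survey.

More is known for $N=D^3$ and $P=S^1\times S^2$, where $A_n^P=\mathrm{Aut}(F_n)$. Hepworth [He] improved the integral range by a constant. Kupers, Miller and Patzt [KMP] obtained slope $2/3$ over $\mathbb Z[1/2]$. The best rational slope is $4/5$, due to Hatcher and Vogtmann [HV2]. With Galatius's theorem [G] it gives
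$$H_i(\mathrm{Aut}(F_n);\mathbb Q)=H_i(\mathrm{Out}(F_n);\mathbb Q)=0\quad\text{for }1\le i\le \tfrac45n-1 .$$
This is the general vanishing range quoted in September 2026 in [GVW].

### New results

Let $e(n)$ be the largest number of pairwise non-isomorphic rooted trees, each with at least five vertices, that have at most $n$ vertices in total. Both $e(n)$ and $n-e(n)$ are nondecreasing, and $e(n)\le n/5$. For example, $e(1000)=139$.

Fewer than $4^r$ rooted trees have fewer than $r$ vertices, so $e(n)\le n/r+4^r$ for every $r\geq1$. Hence
$$e(n)=O(n/\log n).$$

**Theorem A.** *Let $P=S^1\times S^2$. For any $N,R,T$, let $K_n$ be $\Gamma_n^P(N,R)$ or $A_n^P(N,R,T)$. Then*
$$H_i(K_n,K_{n-1};\mathbb Q)=0\quad\text{for }i<n-e(n).$$

**Corollary B.** *Let $0<i<n-e(n+1)$.*

1. *$H_i(\mathrm{Aut}(F_n);\mathbb Q)=H_i(\mathrm{Out}(F_n);\mathbb Q)=0$.*
2. *In Theorem A, suppose that $\partial_0N$ is a sphere. Then $H_i(K_n;\mathbb Q)$ is unchanged by adding to $N$ summands $D^3$ or $S^1\times D^2$ whose boundaries are added to $R$.*

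**Theorem C.** *Let $N,R,P$ be arbitrary and $K_n=\Gamma^P_n(N,R)$.*

1. *$H_i(K_n,K_{n-1};\mathbb Z)=0$ for $2i<n$.*
2. *$H_i(K_n,K_{n-1};\mathbb Q)=0$ for $3i<2n-b_1(P)$.*
3. *If $N=D^3$ and $P$ is the exterior of a non-invertible knot, then $H_{2k}(K_{3k},K_{3k-1};\mathbb Q)\neq0$ for all $k\ge1$.*

The improvements in slope are rational. The integral gain in C(1) is only one more case of surjectivity. I do not claim that Theorem A is optimal.

### Method

The Degree Theorem [HV1] gives a free graded-commutative model for the chains on $\coprod_n B\mathrm{Aut}(F_n)$. Its only generators of slope less than one come from trees. We describe these through the pre-Lie operad and show that certain quadrics in their differential have no nontrivial common zero. A Koszul complex estimate then gives Theorem A for $\mathrm{Aut}(F_n)$. This occupies §§2–3.

In §§4–5 a connectivity theorem transfers vanishing ranges from $N=D^3$ to every $N$. Studying stability through the generators of such an algebra is the viewpoint of Galatius, Kupers and Randal-Williams [GKRW].

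## 2. A non-vanishing result for rooted trees

In §§2–3 all vector spaces are complex.

Write $|t|$ for the number of vertices of a rooted tree $t$, and call $t$ *odd* or *even* according to the parity of $|t|$. A *branch* at a vertex is a child of that vertex together with all its descendants.

An *orientation* of $t$ is an ordering of its edges. Permuting the edges multiplies $t$ by the sign of the permutation. Thus a tree with an automorphism that is odd on edges equals zero. Call the other trees *admissible*.

Let $\mathcal T_m$ be the span of the oriented rooted trees with $m$ vertices, and let $x\in\mathcal T_1$ be the one-vertex tree. Let $\mathcal U$ be the span of the oriented rooted trees with one marked vertex, where isomorphisms must preserve the mark. We use three operations.

* **Insertion** $u\circ t$, for $u$ marked. Replace the mark by $t$, joining the parent of the mark, if there is one, to the root of $t$. Sum over all ways of reattaching the branches at the mark to vertices of $t$. The edges of $u$ come first in the orientation. If $t$ is marked, the result keeps that mark. This makes $\mathcal U$ an associative algebra.
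* **Grafting** $t\triangleleft t'$. Sum over the ways of attaching $t'$ as a new branch at a vertex of $t$. The new edge comes first, followed by the edges of $t$ and then those of $t'$.
* **Marking** $D:\mathcal T_m\to\mathcal U$. Sum over the ways of marking a vertex.

Give an odd branch *load* 1 and an even branch load 2. The load of a vertex is the sum of the loads of its branches. For $0\ne u\in\mathcal U$, let $\ell(u)$ be the largest load of the mark among the admissible trees occurring in $u$.

The next lemma is a concrete analogue of the Aubry–Lemaire criterion [AL] for an enveloping algebra to be a domain.

**Lemma 2.1.** *If $u,u'\in\mathcal U$ are nonzero, then $u\circ u'\ne0$ and $\ell(u\circ u')=\ell(u)+\ell(u')$.*

*Proof.* For an odd tree $c$, form $c^\sharp$ by attaching a second copy of $c$ as a new branch at the root of $c$. A tree has at most one edge that splits its vertices into equal halves. Hence $c^\sharp$ determines $c$, and it is admissible exactly when $c$ is.

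A marked tree is determined by two pieces of data. Its *crown* is the multiset of branches at the mark. Its *stem* is the word of rooted trees left at the proper ancestors of the mark when the edges from the root to the mark are deleted. The marked tree is admissible exactly when all these trees are admissible and no odd branch is repeated in the crown.

Introduce a commuting variable $X_a$ for each admissible rooted tree $a$ not of the form $c^\sharp$. Encode such a branch $a$ by $X_a$, and a branch $c^\sharp$ by $X_c^2$. This identifies admissible crowns with monomials. So the basis of $\mathcal U$ is identified, up to signs, with a monoid $\mathcal M$: the product of the free monoid of stems and the free commutative monoid of monomials.

Give branches weights in the lexicographically ordered monoid $\mathbb N^2$:
$$w(a)=(1,|a|^2)\ \text{ for $a$ odd},\qquad w(c^\sharp)=(2,2|c|^2),\qquad w(a)=(2,0)\ \text{ otherwise}.$$
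Summing over the crown gives an additive function on $\mathcal M$ whose first coordinate is the load. We claim that for $u,u'\in\mathcal M$,
$$u\circ u'=\pm\,uu'+(\text{terms of smaller weight}).\tag{1}$$

Consider one term of $u\circ u'$. A branch of the crown of $u$ keeps its weight if it is attached to the mark of $u'$. It loses its weight if it is attached to the stem of $u'$.

Suppose some branches are attached to a branch $b$ of the crown of $u'$. They merge with $b$ into one branch, of load at most 2. The total load therefore drops unless just one branch $a$ is attached to $b$ and both are odd. In that case the second coordinate of the merged weight is at most
$$\tfrac12(|a|+|b|)^2\le |a|^2+|b|^2 .$$
Equality throughout requires that $|a|=|b|$ and that the merged branch is some $c^\sharp$. By uniqueness of the halving edge, this means that $a\cong b$ and that $a$ is attached at the root of $b$.

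So in a term of full weight, each branch is attached either to the mark or, if it is odd, to the root of an isomorphic branch. Exactly one such term has no repeated odd branch, and it is $\pm uu'$. This proves (1).

Order $\mathcal M$ first by weight, then by the length-lexicographic order on stems, and then lexicographically on monomials. This total order is preserved by multiplication on either side. By (1), leading terms multiply, and the lemma follows. ∎

**Proposition 2.2.** *If $m\ge3$ is odd and $0\neq p\in\mathcal T_m$, then*
$$Dp\circ(x\triangleleft p)-p\triangleleft p\neq0 .$$

*Proof.* Let $h$ be the largest load of any vertex in any tree occurring in $p$. Marking vertices of admissible trees causes no cancellation, so $\ell(Dp)=h$. A tree with at least three vertices either has a vertex with two branches or is a path, and then it has a branch with two vertices. So $h\ge2$.

Apply $D$ to the displayed expression. The terms of $D\big(Dp\circ(x\triangleleft p)\big)$ whose mark lies in the inserted copy of $p$ add up to
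$$Dp\circ\rho\circ Dp,$$
where $\rho$ is the one-edge tree with its leaf marked. By Lemma 2.1 this element has $\ell=2h$.

In every other term the mark has load at most $h+1$:

* If the mark is a surviving vertex of the outer copy of $p$, at most one of its branches has changed size.
* Suppose the mark is the vertex $x$, which replaced a vertex $v$. If it keeps all the branches of $v$, it gains one odd branch. Otherwise it loses at least one branch and gains one of load at most 2.
* In $p\triangleleft p$, a vertex gains one odd branch, or has one branch enlarged, or is unaffected.

Since $2h>h+1$, the terms of load $2h$ do not cancel. ∎

## 3. Automorphisms of free groups

**Theorem 3.1.** *$H_i(\mathrm{Aut}(F_n),\mathrm{Aut}(F_{n-1});\mathbb Q)=0$ for $i<n-e(n)$.*

It suffices to prove this over $\mathbb C$.

### 3.1. A free commutative model

Consider finite connected based graphs $\gamma$ without separating edges, whose non-base vertices have valence at least 3. If $\gamma$ has rank $n$, its *degree* is
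$$\deg\gamma=\sum_{v\ne *}(\mathrm{val}(v)-2)=2n-\mathrm{val}(*).$$

We use the following results of [HV1, HV2]. The group $\mathrm{Aut}(F_n)$ acts with finite stabilizers on a contractible cube complex $L_n$, the spine of Auter space. Its cubes are the pairs $(\gamma,\Phi)$ consisting of a marked graph and a forest in it. The dimension of the cube is the number of edges of $\Phi$.

**Degree Theorem** ([HV1]; see also [MZ]). *The subcomplex $L_{n,k}$ of cubes with $\deg\gamma\le k$ is $(k-1)$-connected.*

Whether separating edges are allowed is immaterial, because collapsing them is a deformation retraction that does not raise degree.

Thus $H_*(\mathrm{Aut}(F_n);\mathbb C)$ is computed by the complex spanned by isomorphism classes of pairs $(\gamma,\Phi)$ of rank $n$, oriented by ordering the edges $f_1,f_2,\dots$ of $\Phi$. The differential is
$$\partial(\gamma,\Phi)=\sum_j(-1)^{j-1}\big[(\gamma/f_j,\Phi/f_j)-(\gamma,\Phi\setminus f_j)\big].$$

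Let $\mathcal C$ be the sum of these complexes over $n\ge0$. Wedge sum makes $\mathcal C$ a commutative differential graded algebra. As an algebra it is free on the span $I$ of the pairs for which $\gamma\setminus *$ is nonempty and connected. Stabilization is multiplication by the loop $\sigma$.

Let $\partial_0$ be the degree-preserving part of $\partial$. It omits exactly the collapses of edges at the base point, and it preserves $I$.

We have $\dim L_{n,k}\le k$. By the Degree Theorem, the chain complex of $(L_{n,k},L_{n,k-1})$ is therefore exact below dimension $k$. It consists of projective $\mathbb C[\mathrm{Aut}(F_n)]$-modules, so its coinvariants are also exact below dimension $k$. Thus $H(\mathcal C,\partial_0)$ is concentrated where dimension equals degree.

It follows that the $\partial_0$-cycles whose dimension equals their degree form a quasi-isomorphic subalgebra
$$\mathcal B=\mathrm{Sym}\big(H(I,\partial_0)\big)\subset\mathcal C ,$$
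where $\mathrm{Sym}$ denotes the free graded-commutative algebra. In the pairs occurring in $\mathcal B$, all non-base vertices are trivalent and $\Phi$ is a spanning tree.

If $\gamma\setminus *$ is connected with first Betti number $g$, then $n=g+\mathrm{val}(*)-1$, so $\deg\gamma=n-1+g$. The number $g$ is preserved by $\partial_0$. Separating $g=0$ from $g\geq1$ gives
$$H(I,\partial_0)=\bigoplus_{m\ge1}W_m\ \oplus\ V^+ .$$
Here $W_m$ has rank $m$ and dimension $m-1$, and $W_1=\mathbb C\sigma$. On $V^+$, dimension is at least rank.

When $g=0$, collapsing an edge from the base point to a trivalent vertex gives a wedge of two graphs with $g=0$. Therefore
$$\partial W_m\subset\sum_{a+b=m}W_aW_b .\tag{2}$$

### 3.2. The tree generators

Let $m\geq2$. A graph of rank $m$ with $g=0$ is obtained from a tree $t$ with $m+1$ legs by identifying the free ends of the legs. Call this graph $\gamma_t$. "Vertex of $t$" will mean inner vertex.

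Let $\mathcal O(m)$ be spanned by the oriented pairs $(t,\Phi)$, where $t$ is trivalent with legs labelled $0,\dots,m$ and $\Phi$ is a spanning tree of $\gamma_t$, modulo the image of the transpose of $\partial_0$. Then
$$W_m^*\cong\mathcal O(m)^{S_{m+1}}\cong\mathcal O(m)_{S_{m+1}} .$$
As in the forested graph complex [CV], the relations are of two kinds.

1. For a forest with one edge fewer than a spanning tree, the sum of its completions to a spanning tree is zero.
2. For a tree with one 4-valent vertex, equipped with a spanning tree, the sum of the three expansions of that vertex is zero. The new edge is added to the spanning tree.

In both cases the added edge comes first in the orientation.

**Lemma 3.2.** *Regard leg $0$ as an output. Then $\mathcal O(m)$ is $S_m$-equivariantly isomorphic to the span of the oriented rooted trees on $\{1,\dots,m\}$. Gluing an output leg to an input leg corresponds to insertion.*

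*Proof.* For now allow the vertices of $t$ to have any valence at least 3. Let $H_v$ be the set of half-edges at $v$. Put
$$E_v=\mathbb C H_v\Big/\sum_{h\in H_v}[h],\qquad E(t)=\bigotimes_vE_v ,$$
where each $E_v$ has odd parity. A spanning tree $\Phi$ selects at each vertex the half-edge pointing along $\Phi$ towards the base point. An ordering of $\Phi$ then orders the vertices. So an oriented spanning tree gives an element of $E(t)$.

*Claim.* This identifies the span of the oriented spanning trees of $\gamma_t$, modulo relations of the first kind, with $E(t)$.

Let $J$ be the join of the sets $H_v$. A cycle in $\gamma_t$ through $r$ vertices of $t$ has $r+1$ edges. So choosing at most one edge at each vertex always gives a forest. This defines a simplicial map from $J$ to the complex of forests of $\gamma_t$.

The preimage of the closed simplex of a nonempty forest $\Phi$ is the join of the sets $H_v\cap\Phi$. It is a cone, because $\Phi$ has a leaf other than the base point. By Quillen's fibre lemma the map is a homotopy equivalence. The only top simplex of $J$ mapping onto a given spanning tree is the selection described above. Taking top reduced cohomology proves the claim.

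Now consider a 4-valent vertex with a selected half-edge $h$. Let $\mathsf J_h$ be the sum of its three expansions, with both new vertices pointing towards $h$ and the farther vertex first.

We have $\sum_h\mathsf J_h=0$. Indeed, on the expansion whose new edge has halves $f$ and $f'$, the four terms add up to $-[f]\otimes[f']-[f']\otimes[f]=0$. So $h\mapsto \mathsf J_h$ factors through $E_v$. Apply the claim to trees with one 4-valent vertex. It shows that the relations of the second kind span exactly the relations $\mathsf J_h$ with arbitrary decorations at the other vertices.

At a trivalent vertex with output $0$ and inputs $a,b$, write
$$[a]=a\triangleleft b,\qquad [b]=b\triangleleft a,\qquad [0]=-a\triangleleft b-b\triangleleft a .$$
The sum of the $E(t)$ over trivalent $t$ is then the free operad on one odd binary operation $\triangleleft$. With the outer operation ordered first,
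$$\mathsf J_a=(a\triangleleft b)\triangleleft c+a\triangleleft(b\triangleleft c)+(a\triangleleft c)\triangleleft b+a\triangleleft(c\triangleleft b),\tag{3}$$
and $\mathsf J_0=-\mathsf J_a-\mathsf J_b-\mathsf J_c$. Relation (3) is the operadic suspension of the pre-Lie relation.

Chapoton and Livernet [CL] proved that the pre-Lie operad is the operad of labelled rooted trees under insertion. Orienting the edges amounts to operadic suspension, because the directed edges of a tree on $\{1,\dots,m\}$ form a basis of $\{z\in\mathbb Z^m:\sum z_i=0\}$, compatibly with insertion. This proves the lemma.

As a check on signs, the first two terms of (3) add up to the tree with root $a$ and children $b,c$. That tree is antisymmetric in $b$ and $c$, as (3) requires. ∎

For odd $m$, the space $W_m$ has even dimension grading. So $\mathrm{Sym}^2W_m$ is the space of quadratic forms on $W_m^*$.

**Proposition 3.3.**

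1. *$\dim W_m$ is at most the number of rooted trees with $m$ vertices, and $W_2=W_3=W_4=0$.*
2. *Let $m\ge3$ be odd. The quadratic forms in the image of the component $W_{2m}\to\mathrm{Sym}^2W_m$ of $\partial$ have no common zero other than $0$.*

*Proof.* Summing over the choice of output leg gives the transfer
$$\nabla:W_m^*\cong\mathcal O(m)_{S_{m+1}}\longrightarrow\mathcal O(m)_{S_m}=\mathcal T_m .$$
It is injective, which gives the bound on $\dim W_m$.

For $m\le4$ there is just one trivalent tree with $m+1$ unlabelled legs. At a vertex with two legs $a,b$ and third half-edge $f$, symmetry gives $[a]=[b]=-\frac12[f]$.

* For $m=2$, the three half-edge classes are equal and sum to zero.
* For $m=3$, the one remaining generator is negated by exchanging the two vertices.
* For $m=4$, we may assume that both outer vertices point to the middle one, and that the middle one points along an inner edge $h$. The three terms of the corresponding relation $\mathsf J_h$ are equal, so each is zero.

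This proves (1).

For (2), let $0\ne\alpha\in W_m^*$ and put $p=\nabla\alpha\neq0$. Evaluating the quadratic forms at $\alpha$ gives an element $\beta\in W_{2m}^*$. We must show that $\beta\neq0$.

The differential (2) collapses a leg belonging to the spanning tree. Transposing this describes $\beta$, up to a nonzero factor that counts labellings. Take two copies of $\alpha$ and sum over the choice of a leg in each. Attach the two chosen legs to a new trivalent vertex, which points along its third edge, a new leg. No signs arise, because each copy has an even number of vertices.

Now compute $\nabla\beta$. Choosing the new leg as output contributes $-2\,p\triangleleft p$. If the output lies in one of the two copies, that copy becomes $Dp$, with its attached leg as the mark. The rest of the tree is $x\triangleleft p$. Hence $\nabla\beta$ is a nonzero multiple of
$$Dp\circ(x\triangleleft p)-p\triangleleft p .$$
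This is nonzero by Proposition 2.2. ∎

### 3.3. Proof of Theorem 3.1

The relative homology in the theorem is the rank $n$ homology of
$$\mathcal B/\sigma=\mathcal B'\otimes\mathrm{Sym}(V^+),\qquad \mathcal B'=\mathrm{Sym}\Big(\bigoplus_{m\ge5}W_m\Big).$$
By (2), $\mathcal B'$ is a subcomplex. Filter by the dimension of the second tensor factor. On the associated graded, the differential acts only on $\mathcal B'$. On $\mathrm{Sym}(V^+)$ dimension is at least rank, and $e$ is nondecreasing. So it suffices to prove the vanishing range for $\mathcal B'$.

A product of $j$ generators of $\mathcal B'$ with total rank $n$ has dimension $n-j$. We must therefore show that homology in rank $n$ has word length $j\le e(n)$.

Give $W_m$ the weight $(1,m^2)$ if $m$ is odd and $(2,m^2/2)$ if $m$ is even. Add weights on products and order them lexicographically. No component $W_{a+b}\to W_aW_b$ of $\partial$ lowers weight. Such a component preserves weight exactly when $a=b$ is odd. The weight filtration is finite in each rank, and its associated graded complex is
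$$\bigotimes_{m\ge3\text{ odd}}\big(\mathrm{Sym}(W_m)\otimes\Lambda(W_{2m})\big)\ \otimes\ \bigotimes_{4\mid m}\Lambda(W_m).$$
The factors on the right have zero differential. Those on the left are the Koszul complexes of the quadrics in Proposition 3.3(2).

Fix an odd $m$ and let $r=\dim W_m$. Since the quadrics have no nontrivial common zero, $r$ general linear combinations of them form a regular sequence. Let $y$ record word length and $z$ record rank. The quotient of $\mathrm{Sym}(W_m)$ by this sequence has Hilbert series $(1+yz^m)^r$. Filter the Koszul complex by the number of remaining exterior generators. Its homology is then bounded coefficientwise by
$$(1+yz^m)^{r}\,(1+yz^{2m})^{\dim W_{2m}-r}.$$

Consequently the Poincaré series of $H(\mathcal B')$ is bounded coefficientwise by
$$\prod_{m\ge5}(1+yz^m)^{\dim W_m}\ \le\ \prod_{|t|\ge5}(1+yz^{|t|}),$$
where $t$ runs over isomorphism classes of rooted trees. If $y^jz^n$ occurs on the right, then $j\le e(n)$ by definition. ∎

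## 4. Splitting complexes

Fix a prime $P\neq S^3$ and put $B_b=D^3\#P^{\#b}$.

In this section a manifold $M$ is compact, connected and oriented. It comes with a subsurface $R\supset\partial_0M$ and a disc $\Delta\subset\partial_0M$. Let $n(M)$ be the number of $P$-summands of $M$ disjoint from $R$. A *hole* is a boundary sphere in $R$ other than $\partial_0M$.

By a *disc* we mean a separating disc $D\subset M$ with $\partial D=\partial\Delta$ whose *left side* $M_D^-$, the side containing $\Delta$, is not a ball. Isotopies fix $\partial D$. The right side $M_D^+$ has $D$ as its distinguished disc, and is allowed to be a ball. Surfaces created by cutting are always added to $R$.

We use three complexes.

* $S(M)$ has as vertices the isotopy classes of discs whose left side is some $B_b$ with $b\ge1$, with its $P$-summands disjoint from $R$. Simplices are systems of such discs that meet only in $\partial\Delta$.
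* $S^\circ(B_n)$, for $n\geq1$, is obtained from $S(B_n)$ by deleting the vertex whose right side is a ball.
* $X(M)$ is the complex of [HW, §4]. For $P=S^1\times S^2$, its simplices are the nonseparating sphere systems. Otherwise they are the systems of disjoint punctured $P$-summands disjoint from $R$. In both cases $X(M)$ is $(n(M)-2)$-connected [HW, Proposition 4.1 and §4.2].

For a simplex $\tau$ of $X(M)$, let $M_\tau$ be the result of cutting along its spheres or deleting its summands, respectively.

Write $h_j(Z)=\widetilde H_{j-1}(Z;\mathbb Z)$, so that simplices are graded by their number of vertices. Call $Z$ *$c$-good* if $h_j(Z)=0$ for $j<c$. Goodness adds under joins. Attaching cones over $c$-good subcomplexes is surjective on $h_j$ for $j\le c$ and bijective for $j<c$.

**Theorem 4.1.** *$S(M)$ is $n(M)$-good, and $S^\circ(B_n)$ is $(n-1)$-good.*

For free groups, the second statement is due to Hepworth [He]. Our proof compares separating with nonseparating systems, following an idea of Looijenga for surfaces [Lo].

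### 4.1. Links

We use the standard fact that a system is determined up to isotopy by the isotopy classes of its members, and that its link is computed in the cut manifold. For spheres this follows from Laudenbach's theorems [La, III.1.3 and V.4.2]: homotopic spheres are isotopic, and the isotopy can be chosen to avoid a given disjoint non-isotopic sphere. For discs, see [HW0, §2] when $\partial_0M$ is a sphere. Here is the argument for general $\partial_0M$.

First, homotopic discs are isotopic. A disc $D$ is determined by a sphere $\Sigma\subset M_D^-$ parallel to $D\cup\Delta$, together with a collar arc from $\Delta$ to $\Sigma$. Given two homotopic discs, we may assume their spheres agree. In the universal cover $\widetilde M$, the two arcs then lead from one lift of $\Delta$ to homologous lifts of $\Sigma$. Part of $\partial\widetilde M$ lies beyond each lift of $\Sigma$, so intersection numbers with proper arcs show that the two lifts coincide. The arcs are therefore homotopic, and hence isotopic by the lightbulb trick [HW, §2].

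Second, homotopies can be moved into the cut manifold. Each side of a disc is a retract of $M$. Also $\pi_2(M_\tau)\to\pi_2(M)$ is injective, since each component of $\widetilde M\setminus\widetilde M_\tau$ contains part of $\partial\widetilde M$. The fact follows by treating the members of a system one at a time.

### 4.2. Allowing holes on the left

Let $\mathcal L$ be a family of nonempty sets of holes. Define $S_{\mathcal L}(M)\supset S(M)$ by also allowing discs whose left side is $B_b$, $b\ge0$, with a set of holes $J\in\mathcal L$.

**Lemma 4.2.** *Let $y$ be a hole, and let $\overline M$ be obtained by filling it. If $S(\overline M)$ is $c$-good, then $S_{\{\{y\}\}}(M)$ is $(c+1)$-good.*

*Proof.* Treat $y$ as a puncture. Call a vertex *special* if its left side is a punctured ball. Special vertices exist, and no two are adjacent. Let $S'$ be the subcomplex spanned by the other vertices. Forgetting $y$ gives a map $f:S'\to S(\overline M)$.

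As for curve complexes [KLS], the fibres of $f$ are trees. To see this, fix a system $s$ in $\overline M$. A simplex mapping onto $s$ is of one of two kinds: a copy of $s$ with $y$ in one of the pieces, or a copy with one disc doubled and $y$ between the two copies.

Carry such a system to $s$ by an ambient isotopy, and lift the track of $y$ to the universal cover of $\overline M$, starting from a fixed lift. The endpoint determines a lifted piece or a lifted disc, respectively. The result is independent of the isotopy, because lifted isotopies fix the boundary of every lifted disc. Every lifted piece and disc arises, by pushing $y$. Two systems with the same result differ by pushing $y$ around a null-homotopic loop, so they are isotopic in $M$.

The fibre over the barycentre of $s$ is therefore the tree dual to the lifted discs. Hence $f$ is a homology equivalence.

The link of each special vertex lies in $S'$ and maps isomorphically to $S(\overline M)$. So adding one special vertex makes $S'$ acyclic. Each further special vertex contributes the reduced homology of the suspension of $S(\overline M)$. ∎

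**Lemma 4.3.** *Suppose that $S(M)$ is $n(M)$-good whenever $n(M)\le m$. Then for all such $M$, the complex $S_{\mathcal L}(M)$ is $n(M)$-good. If $\mathcal L\ne\varnothing$, it is $(n(M)+1)$-good.*

*Proof.* Write $n=n(M)$. To enlarge $\mathcal L$ by one set $J$, add the new vertices $D$ in decreasing order of $n(M_D^-)$. New vertices with equal values are not adjacent. Each is attached along
$$S_{\mathcal L^-}(M_D^-)*S_{\mathcal L^+}(M_D^+),\tag{4}$$
where
$$\mathcal L^-=\{I\in\mathcal L:I\subsetneq J\},\qquad \mathcal L^+=\{I\setminus J: J\subsetneq I\in\mathcal L\}.$$
We have $n(M_D^-)+n(M_D^+)=n$. By induction on $|\mathcal L|$, over all manifolds at once, (4) is $n$-good and so is every $S_{\mathcal L}(M)$. It also follows that enlarging $\mathcal L$ is surjective on $h_n$.

It remains to show that $h_n(S_{\{I\}}(M))=0$ for a single nonempty set $I$. We induct on $|I|$. The case $|I|=1$ is Lemma 4.2.

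Otherwise choose $y\in I$ and enlarge $\{I\}$ by $J=\{y\}$. Then $\mathcal L^+=\{I\setminus\{y\}\}$, so (4) is $(n+1)$-good by induction. Hence
$$h_n(S_{\{I\}}(M))\cong h_n(S_{\{I,\{y\}\}}(M)).$$
The right side is a quotient of $h_n(S_{\{\{y\}\}}(M))=0$. ∎

### 4.3. Proof of Theorem 4.1

We induct on $n=n(M)$. The case $n=0$ is vacuous. Let $Y\subset S(M)*X(M)$ be the complex of disjoint pairs $(s,\tau)$, where either part may be empty.

For a fixed $s$, the possible $\tau$ form the join of the complexes $X$ of the pieces cut out by $s$. This join is $n$-good. Filtering the augmented chain complex of $Y$ by the number of discs shows that $Y$ is $n$-good.

Now fix $\tau$ with $p\ge1$ vertices. Then $n(M_\tau)=n-p$. Each vertex of $\tau$ gives a block of holes in $M_\tau$: two holes if $P=S^1\times S^2$, and one otherwise. The possible $s$ form $S_{\mathcal L}(M_\tau)$, where $\mathcal L$ consists of the nonempty unions of blocks. By Lemma 4.3 this complex is $(n-p+1)$-good.

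Filtering by $p$ gives $h_j(Y,S(M))=0$ for $j\le n$. Hence $S(M)$ is $n$-good.

For the second statement, induct on $n$ and define $Y^\circ$ in the same way from $S^\circ(B_n)$. It is again $n$-good. For a fixed $\tau$ with $p\geq1$ vertices, let $J$ be the set of all holes of $M_\tau$. The complex of possible $s$ is built from the $(n-p)$-good complex $S_{\mathcal L\setminus\{J\}}(M_\tau)$ by adding vertices with hole set $J$, in the same order as before. They are attached along complexes
$$S_{\mathcal L\setminus\{J\}}(M_D^-)*S^\circ(B_c),\qquad 1\le c\le n-p .$$
These are $(n-p-1)$-good, by Lemma 4.3 and induction. So the complex of possible $s$ is $(n-p)$-good. Thus $h_j(Y^\circ,S^\circ(B_n))=0$ for $j<n$, and $S^\circ(B_n)$ is $(n-1)$-good. ∎

## 5. Proofs of the main results

Stabilization by a connected sum is a composite of stabilizations by its prime summands, and their first Betti numbers are at most $b_1(P)$. So we may assume that $P$ is prime. All our ranges are nondecreasing in $n$, so after reindexing we may also assume that $n(N)=0$.

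### 5.1. Passing from the ball to $N$

If $K_n=\Gamma_n^P(N,R)$, put $G_n=\Gamma_n^P(D^3,\partial D^3)$. If $P=S^1\times S^2$ and $K_n=A_n^P(N,R,T)$, put $G_n=\mathrm{Aut}(F_n)$. In both cases $G_0=1$, in the first by Cerf's theorem.

Build $N_n$ by gluing $n$ copies of $B_1$ and then $N$ in a row along discs. This gives associative homomorphisms
$$G_a\times G_b\to G_{a+b},\qquad G_a\times K_b\to K_{a+b}.$$

These are injective. The first is the case $N=D^3$ of the second. The second is injective on $K_b$ by [HW, Proposition 2.3], so it suffices to show that $g=1$ for every $(g,k)$ in its kernel. For $G_a=\mathrm{Aut}(F_a)$ this is seen on fundamental groups.

For mapping class groups it follows from the proof of that proposition. After deleting a ball near the gluing disc, we may assume that $\partial_0N$ is a sphere. Both sides of the gluing disc are retracts, so Laudenbach's theorem lets us isotope $g$ and $k$ to be supported in the punctured prime summands. The product of the mapping class groups of these summands injects; this is the map $\Psi$ in that proof. Hence $g=1$.

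Below, $\Bbbk$ is $\mathbb Z$ or $\mathbb Q$, and $H_*(G_0,G_{-1})$ means $H_*(G_0)$.

**Proposition 5.1.** *If $H_i(K_n,K_{n-1};\Bbbk)\neq0$, then $H_d(G_a,G_{a-1};\Bbbk)\ne0$ for some $0\le a\le n$ and some $d\le i-(n-a)$.*

*Proof.* Use normalized bar chains and the shuffle product. Then $\mathbf A=\bigoplus_n C_*(G_n;\Bbbk)$ is an augmented differential graded algebra, and $\mathbf M=\bigoplus_n C_*(K_n;\Bbbk)$ is a left module over it. Call $n$ the *rank*.

The group $K_n$ acts on $S(N_n)$. Each vertex is the frontier of a regular neighbourhood of $\Delta$ together with a simplex of the tethered complex $X^A$ of [HW]. So by [HW, §4.3 and Lemma 4.6(i)], the twists act trivially, and the action is transitive on vertices with a given value of $n(M_D^-)$.

Applying this one disc at a time shows that the $n$ gluing discs span a strict fundamental domain. By isotopy extension and the injectivity above, the stabilizer of a face with $p$ vertices is
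$$G_{n_1}\times\dots\times G_{n_p}\times K_{n_0},\qquad n_1,\dots,n_p\ge1,\quad n_0\geq0,\quad \textstyle\sum_j n_j=n .$$
Deleting a vertex merges two adjacent factors.

By Shapiro's lemma and the Eilenberg–Zilber theorem, the rank $n$ part of the bar complex $B(\Bbbk,\mathbf A,\mathbf M)$ therefore computes the hyperhomology of $K_n$ with coefficients in the augmented chains of $S(N_n)$, graded by number of vertices. Theorem 4.1 gives
$$\mathrm{Tor}^{\mathbf A}_d(\Bbbk,\mathbf M)_n=0\quad\text{for }d<n.\tag{5}$$

Let $\sigma\in C_0(G_1)$ be the generator. Let $\mathbf Q$ be the mapping cone of left multiplication by $\sigma$ on $\mathbf A$. It is a right $\mathbf A$-module, and its homology in rank $a$ is $H_*(G_a,G_{a-1})$. The complex $B(\mathbf Q,\mathbf A,\mathbf M)$ is equivalent to the cone of $\sigma$ on $\mathbf M$. So its homology in rank $n$ is $H_*(K_n,K_{n-1})$.

Filter this complex by the rank of the $\mathbf Q$ factor. The graded pieces in rank $n$ are $\mathbf Q_a\otimes B(\Bbbk,\mathbf A,\mathbf M)_{n-a}$. The proposition follows from (5) and the Künneth theorem. ∎

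The argument for (5) also applies to $S^\circ(B_n)$, where $p$ discs give $p+1$ bar factors. It yields
$$\mathrm{Tor}_d^{\mathbf A}(\Bbbk,\Bbbk)_n=0\quad\text{for }d<n.\tag{6}$$

### 5.2. Proof of Theorem A and Corollary B

Let $P=S^1\times S^2$. The map $G_a\to\mathrm{Aut}(F_a)$ is onto with finite kernel [La], so it is a rational homology isomorphism. Suppose $H_i(K_n,K_{n-1};\mathbb Q)\ne0$. By Proposition 5.1 and Theorem 3.1, there is $a\le n$ with
$$i\ \ge\ (a-e(a))+(n-a)\ \ge\ n-e(n).$$
This proves Theorem A.

For $i<n-e(n+1)$ it follows that $H_i(K_n;\mathbb Q)$ equals its stable value. For $\mathrm{Aut}(F_n)$ and $i>0$, the stable value is zero [G]. The rational homology of $\mathrm{Aut}(F_n)$ surjects onto that of $\mathrm{Out}(F_n)$ [CHKV, Theorem 2.4]. This proves B(1).

The maps in B(2) commute with stabilization up to conjugation. They are isomorphisms on $H_i$ for large $n$, by [HW, Theorem 1.1(ii)]. So they are isomorphisms throughout the stable range. ∎

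### 5.3. Proof of Theorem C

The groups $G_n$ form a symmetric monoidal groupoid under gluing; see [RW]. In particular there are compatible homomorphisms $S_n\to G_n$, and conjugation by a block transposition exchanges the factors of $G_a\times G_b$.

**(1)** We use the following result of [GKRW, Theorems 14.4 and 18.1]. Suppose a rank-graded $E_2$-algebra is $\mathbb Z$ in rank zero, has $H_0=\mathbb Z[\sigma]$, and satisfies (6). Then the cone of $\sigma$ has no homology in rank $a$ and dimension $d$ with $2d<a$.

So $H_d(G_a,G_{a-1};\mathbb Z)=0$ for $2d<a$. By Proposition 5.1, a nonzero group $H_i(K_n,K_{n-1};\mathbb Z)$ has $2i\ge a+2(n-a)\ge n$.

**(2)** By Theorem A we may assume $P\ne S^1\times S^2$. The quotient map
$$\mathbf A\to\bigoplus_nC_*(G_n;\mathbb Q)_{S_n},$$
where $S_n$ acts by conjugation, is a quasi-isomorphism onto a graded-commutative algebra. Take a rank-graded minimal model $\mathrm{Sym}(V)$ of the target. Then $\mathrm{Tor}^{\mathbf A}(\mathbb Q,\mathbb Q)\cong\mathrm{Sym}(V[1])$. By (6), a generator of rank $a$ and dimension $d$ has $d\ge a-1$.

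The groups $H_d(G_a,G_{a-1};\mathbb Q)$ are the homology of $\mathrm{Sym}(V/\mathbb Q\sigma)$. Every generator of this algebra satisfies $3d\ge2a$, except those with $(a,d)=(2,1)$. These are exterior, satisfy $3d=2a-1$, and number $b=\dim H_1(G_2,G_1;\mathbb Q)$. Therefore
$$H_d(G_a,G_{a-1};\mathbb Q)=0\quad\text{for }3d<2a-b .$$

The group $G_n$ is generated by $G_1^n$, by $S_n$, and by slides of one summand around loops in another [Mc]. In $G_2$, the slides of the first summand form the image of a homomorphism from the fundamental group $\pi_1P\times\mathbb Z/2$ of the oriented frame bundle of $P$. The slides of the second summand are conjugate to these, and the two copies of $G_1$ are conjugate. Hence $b\le b_1(P)$.

By Proposition 5.1, a nonzero group $H_i(K_n,K_{n-1};\mathbb Q)$ has
$$3i\ge 2a-b+3(n-a)\ge2n-b_1(P).$$

**(3)** We adapt the forest classes of Jensen, McCammond and Meier [JMM]. Non-invertible knots exist [Tr]. An orientation-preserving diffeomorphism of the exterior $P$ of such a knot extends over $S^3$ [GL], so it acts trivially on $H_1(P)=\mathbb Z$.

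Write $\pi_1B_n=\Pi_1*\dots*\Pi_n$. Let $\chi_j:\pi_1B_n\to\mathbb Z$ abelianize the $j$th factor and kill the others. The generators listed in (2) show that $G_n$ permutes the $\chi_j$ and, correspondingly, the conjugacy classes of the $\Pi_j$. Let $G_n'$ be the kernel of this permutation action.

For $g\in G'_n$, write $g(\Pi_i)=w_i\Pi_iw_i^{-1}$. For $i\neq j$, the formula $c_{ij}(g)=\chi_j(w_i)$ defines a class $c_{ij}\in H^1(G_n';\mathbb Q)$. Put
$$\kappa=\sum\ \prod_{(i,j,l)}c_{ij}c_{jl}\ \in\ H^{2k}(G'_{3k};\mathbb Q)^{S_{3k}}=H^{2k}(G_{3k};\mathbb Q),$$
where the sum runs over the partitions of $\{1,\dots,3k\}$ into $k$ ordered triples. Every term involves every index, so $\kappa$ restricts to zero on $G_{3k-1}$.

In $G_3'$, let $\phi$ slide summand 1 around a meridian of summand 2. Let $\psi$ slide the whole submanifold $B_2$ containing summands 1 and 2 around a meridian of summand 3. They have disjoint supports, so they commute. The only nonzero values of the $c_{ij}$ on them are $c_{12}(\phi)$, $c_{13}(\psi)$ and $c_{23}(\psi)$, each equal to $\pm1$.

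Taking $k$ copies gives a homomorphism $\mathbb Z^{2k}\to G'_{3k}$. Exactly one term of $\kappa$ has nonzero pullback, and that pullback generates $H^{2k}(\mathbb Z^{2k};\mathbb Q)$. Thus $\kappa\neq0$, and $H_{2k}(G_{3k-1};\mathbb Q)\to H_{2k}(G_{3k};\mathbb Q)$ is not surjective. ∎
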